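\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\EE{\mathbb{E}}\def\PP{\mathbb{P}}\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}\def\ZZ{\mathbb{Z}}\def\cG{\mathcal{G}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\pow}{pow}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sm}{sm}

\begin{document}

\title{\bfseries Sharp asymptotics for the repeated odd cycle game}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the $n$-fold parallel repetition of the odd cycle game on a cycle of length $m$, we prove that the least probability of losing is $(1+o(1))\sqrt{\pi n}/m$ whenever $n\to\infty$ and $n/m^2\to0$. This probability was previously known up to a constant factor. An asymptotically optimal strategy is given by a Poisson-Laguerre tessellation of the discrete torus. The matching bound for arbitrary strategies rests on a dimension-free form of the Gaussian multi-bubble theorem for small positive noise, and on a comparison of sign steps with sparse Gaussian steps. As a by-product, the standard simplex conjecture holds to first order for small noise, uniformly in the dimension and in the number of parts.\\

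\noindent{\bf Keywords}. Gaussian multi-bubble theorem; Gaussian-Voronoi tessellation; noise sensitivity; odd cycle game; parallel repetition; Poisson-Laguerre tessellation\\
{\bf MSC}. Primary 60D05; 68Q87; Secondary 60E15; 49Q20
\end{abstract}

\section{Introduction}

In a two-player game a referee sends correlated questions to two players, who answer without communicating. The value of the game is the largest probability with which they can win. In the $n$-fold parallel repetition, $n$ independent pairs of questions are sent at once and all rounds have to be won. How the value decays with $n$ is a basic question in hardness of approximation and in the study of Bell inequalities \cite{CHTW,Raz98}. In this article we find the exact asymptotics for the standard test case, the odd cycle game, in the whole range where $n$ is large and the value is close to one.

\paragraph{The model (odd cycle game).}
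Let $m\ge3$ be odd. The referee draws $x\in\ZZ_m^n$ and $e\in\{0,1\}^n$ uniformly and independently, and sends $x$ to Alice and $x+e$ to Bob. Each player returns an element of $\ZZ_2^n$, and they win if the two answers differ by $e$. Thus in every round they pretend to have a proper two-colouring of the $m$-cycle. We call this game $\cG_m^n$. For a single round, $\val(\cG_m^1)=1-1/(2m)$.

\paragraph{Parallel repetition and partitions.}
Feige, Kindler and O'Donnell \cite{FKO} related $\cG_m^n$ to periodic foams. They proved that, for $n\le m^2$, the loss $1-\val(\cG_m^n)$ is at least of order $\sqrt n/m$ up to a logarithmic factor. Raz \cite{Raz11} found a strategy with loss $O(\sqrt n/m)$ and thereby disproved strong parallel repetition. His construction was developed further in \cite{AK,BHHRRS,KORW}. Dinur and Steurer \cite{DS} removed the logarithm from the lower bound, so the order $\sqrt n/m$ is known. To our knowledge, neither the constant nor its existence was known.

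On the geometric side, the closest work is that of Novaga and Song \cite{NS}. They bound the surface area of high-dimensional parallelohedra from below by combining the Gaussian multi-bubble theorem of Milman and Neeman \cite{MN} with exponential clocks, and averaging over the centre of the Gaussian measure. We use both devices. A bound on surface area does not, however, give a bound for the game, for two reasons. First, a strategy need not be regular at the scale of one step, and the dimension and the number of cells grow while the step shrinks. Second, even a flat interface with unit normal $\nu$ is crossed by a random sign vector $\eps$ at a rate proportional to $\EE|\langle\eps,\nu\rangle|$. This can equal $1/\sqrt2$, which is less than the Gaussian value $\sqrt{2/\pi}$.

\paragraph{Main results.} Our results concern the game and Gaussian space.

\smallskip
\textbf{The value of the game:} In Theorem \ref{thm:main} we prove that
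\[
1-\val(\cG_m^n)=(1+o(1))\,\frac{\sqrt{\pi n}}{m}\qquad\text{as } n\to\infty,\quad n/m^2\to0 .
\]
The limit behaviour of our strategy has a parallel in the work of Gusakova and in Wolde-L\"ubke \cite{GW}. They identify limits of Poisson-Laguerre tessellations by following only the intensity of those nuclei which can have small power in a given window. We let the players share a Poisson-Laguerre tessellation of the torus, take their two questions as the window, and let the dimension grow. The intensity of the relevant nuclei then converges to that of the Gaussian-Voronoi tessellation of the line (Theorem \ref{thm:window}), and this limit produces the constant. In our setting the void probabilities can be integrated exactly. Most of the article is devoted to showing that no other strategy does better.

\smallskip
\textbf{Gaussian noise sensitivity:} The main tool for this is Proposition \ref{prop:noise}, which extends the multi-bubble bound to small positive noise with an error that is independent of the dimension. It also yields Theorem \ref{thm:simplex}. Among partitions of Gaussian space into $q$ parts of equal measure, the regular simplicial one is asymptotically least sensitive to a rotation by the angle $\theta$, as soon as $\theta\sqrt{\log q}\to0$.

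\paragraph{Structure of the paper.}
Section \ref{sec:prelim} fixes notation and rewrites the game as a partition problem. The theorems are stated in Section \ref{sec:results} and the auxiliary results in Section \ref{sec:tech}. Section \ref{sec:game} treats the game and Section \ref{sec:simplex} treats Gaussian space. The auxiliary results are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Frequently used notation}

We write $|\cdot|$ for the Euclidean norm and for Lebesgue measure, and $e_i$ for the standard basis vectors. We put $[q]=\{1,\dots,q\}$ and $\TT=\RR/2\ZZ$. The vector $\eps$ is uniform on $\{-1,1\}^n$. The standard Gaussian measure is $\gamma$, and $\varphi$ and $\Phi$ are its one-dimensional density and distribution function. The vectors $Z,Z'$ are independent and standard Gaussian, and $Z_\theta=Z\cos\theta+Z'\sin\theta$.

For $L\ge1$ let $g(L)$ be the mean of the distribution function $\Phi^L$. For integer $L$ this is the expected maximum of $L$ independent standard Gaussian variables. The function $g$ is continuous and increasing, $g(1)=0$, $g(q)\le\sqrt{2\log q}$ for integers $q$, and $g(L)\sim\sqrt{2\log L}$ as $L\to\infty$. For a probability vector $\mu$ we set
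\[
\Psi(\mu)=\sum_{i:\,\mu_i>0}\mu_i\,g(1/\mu_i).
\]
On each finite-dimensional simplex $\Psi$ is continuous.

\subsection{Strategies as partitions of a torus}\label{sec:torus}

Call a point of $\ZZ_{2m}^n$ or $\ZZ_{4m}^n$ \emph{even} or \emph{odd} if all its coordinates are. Since $m$ is odd, a question together with an answer is an element of $\ZZ_m^n\times\ZZ_2^n\cong\ZZ_{2m}^n$. The players win exactly when their elements satisfy $\tilde y=\tilde x+e$.

Represent Alice's element by the even point $2\tilde x\in\ZZ_{4m}^n$ and Bob's by the odd point $2\tilde y-(1,\dots,1)$. The questions then become $X$ and $X+\eps$, where $X$ is a uniform even point of $\ZZ_{2m}^n$. A deterministic strategy is a map $\ell$ that assigns to every even or odd point of $\ZZ_{2m}^n$ one of its lifts in $\ZZ_{4m}^n$. It wins if and only if
\begin{equation}\label{eq:win}
\ell(X+\eps)=\ell(X)+\eps .
\end{equation}
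Shared randomness does not change the value.

Fix a deterministic strategy, and let $\eta$ be its probability of losing. For even or odd $z\in\ZZ_{4m}^n$ define the colour $c_0(z)\in\ZZ_2^n$ by $z=\ell(z\bmod 2m)+2m\,c_0(z)$. By \eqref{eq:win},
\begin{equation}\label{eq:eta}
\PP\big(c_0(z)\ne c_0(z+\eps)\big)=\eta
\end{equation}
if $z$ is a uniform even point independent of $\eps$. By symmetry the same holds for a uniform odd point.

Define $c\colon\TT^n\to\ZZ_2^n$ by $c(y)=c_0(2\lfloor my\rfloor)$, with the integer part taken coordinatewise. Then $c(y+\tau)=c(y)+\tau$ for $\tau\in\{0,1\}^n$. In particular, the translates of any one cell of $c$ by $\{0,1\}^n$ are pairwise disjoint. For $w\in\RR^n$ and $y$ uniform on $\TT^n$ we put
\begin{equation}\label{eq:D}
D(w)=\PP\big(c(y)\ne c(y+w)\big).
\end{equation}

\subsection{Laguerre tessellations with exponential heights}\label{sec:laguerre}

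Let $V$ be a finite set with counting measure, or $\RR$ with Lebesgue measure. To each location $w$ attach a probability density $p_w$ on $V$. Take a Poisson process of nuclei $(v,h)\in V\times\RR$ with intensity measure $e^h\dd v\dd h$, and set
\[
\pow(w,(v,h))=h-\log p_w(v)\in(-\infty,\infty].
\]
For every $w$ the finite powers form a Poisson process with intensity $e^s\dd s$. Hence almost surely there is a unique nucleus of least power, which we call the nucleus of $w$. Locations with the same nucleus form a cell.

For $V=\RR$ and $p_w=\varphi(\cdot-w)$, twice the power is $|w-v|^2+2h$ up to an additive constant. This is the Poisson-Laguerre tessellation with height density proportional to $e^{h/2}$, that is, the one-dimensional \emph{Gaussian-Voronoi tessellation}; see \cite{GKT,GW}.

\subsection{Gaussian partitions}

A \emph{partition} of $\RR^k$ is a Borel map $c$ into a finite set. Its cells are $A_i=c^{-1}(i)$, their masses are $\mu_i(c)=\gamma(A_i)$, and its noise sensitivity is
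\[
N_\theta(c)=\PP\big(c(Z)\ne c(Z_\theta)\big).
\]
Let $\mathbf c=(\ind_{A_i})_i$, and let $\Pi_l$ be the projection in $L^2(\gamma)$ onto the Hermite polynomials of degree $l$. Then $\sum_l\|\Pi_l\mathbf c\|^2=1$ and
\begin{equation}\label{eq:hermite}
1-N_\theta(c)=\sum_{l\ge0}\cos^l\theta\,\|\Pi_l\mathbf c\|^2 .
\end{equation}
So $N_\theta(c)$ is non-decreasing on $[0,\pi/2]$. The process $(Z_\theta)$ is stationary. Cutting $[0,\vartheta]$ into $\lceil\vartheta/\theta\rceil$ equal pieces, as in \cite{KKO}, therefore gives
\begin{equation}\label{eq:subadd}
N_\vartheta(c)\le(\vartheta/\theta+1)\,N_\theta(c),\qquad \vartheta\ge0,\quad 0<\theta\le\pi/2 .
\end{equation}

The Gaussian perimeter $\Per(A)$ is the supremum of $\int_A(\operatorname{div}Y-\langle x,Y\rangle)\dd\gamma$ over smooth compactly supported vector fields with $|Y|\le1$. We use the following result.

\begin{theorem}[Milman and Neeman {\cite[Theorem 1.1]{MN}}]\label{thm:MN}
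Let $2\le q\le k+1$. Among all partitions of $\RR^k$ into $q$ cells with prescribed positive masses, the sum $\sum_i\Per(A_i)$ is minimized by the Voronoi cells of $q$ suitably placed equidistant points.
\end{theorem}

\section{Limit theorems}\label{sec:results}

\subsection{The value of the repeated game}

\begin{theorem}\label{thm:main}
For every $\beta>0$ there is $n_0$ such that, for all $n\ge n_0$ and all odd $m\ge n_0\sqrt n$,
\[
(1-\beta)\frac{\sqrt{\pi n}}{m}\;\le\;1-\val(\cG_m^n)\;\le\;(1+\beta)\frac{\sqrt{\pi n}}{m}.
\]
\end{theorem}

The strategy behind the upper bound can also be analysed when $n$ has order $m^2$.

\begin{theorem}\label{thm:window}
Let $m\to\infty$ through odd integers and let $\pi\sqrt n/m\to\sigma\in(0,\infty)$. Then
\[
\liminf\val(\cG_m^n)\ge F(\sigma):=\int_\RR\Big(\frac{\Phi(v)}{\varphi(v)}+\frac{\Phi(\sigma-v)}{\varphi(\sigma-v)}\Big)^{-1}\dd v .
\]
The number $F(\sigma)$ is the probability that $0$ and $\sigma$ lie in the same cell of the Gaussian-Voronoi tessellation of $\RR$.
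\end{theorem}

\begin{remark}
We do not prove that $F(\sigma)$ is also an upper bound for fixed $\sigma>0$. Moreover, one step in the proof of Theorem \ref{thm:main} uses compactness, so we obtain no explicit dependence of $n_0$ on $\beta$.
\end{remark}

\subsection{The standard simplex conjecture for small noise}

Let $c_q$ be the partition of $\RR^q$ according to the largest coordinate. The standard simplex conjecture of Isaksson and Mossel \cite{IM}, in its equal-mass form, asserts that $c_q$ minimizes $N_\theta$ for $0<\theta<\pi/2$ among partitions into $q$ cells of mass $1/q$. For fixed $q$, a reduction to bounded dimension is due to Heilman and Tarter \cite{HT}. The following first-order version is uniform in $q$.

\begin{theorem}\label{thm:simplex}
For every $\beta\in(0,1)$ there is $a_0>0$ with the following property. Let $q\ge2$ be an integer, let $0<\theta\le a_0/\sqrt{\log q}$, and let $c$ be a partition of any $\RR^k$ whose cells have mass at most $1/q$. Then
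\[
N_\theta(c)\ge(1-\beta)\,\frac{\theta\,g(q)}{\sqrt\pi}\ge(1-\beta)\,N_\theta(c_q).
\]
\end{theorem}

\section{Technical preparations}\label{sec:tech}

The statements of this section are proved in Section \ref{sec:proofs}.

\subsection{Two locations in a Laguerre tessellation}

The first lemma shows that the probability of sharing a nucleus depends only on the law of one likelihood ratio. The identity is known in the theory of correlated sampling; see \cite{AS,MJ}.

\begin{lemma}\label{lem:agree}
In the setting of Section \ref{sec:laguerre} fix two locations $w,w'$. Let $\Lambda=p_{w'}(v)/p_w(v)$, where $v$ has density $p_w$. Let $\Lambda'$ be an independent copy of $\Lambda$, and put $d(\lambda)=\EE(\lambda-\Lambda')_+$. Then $\lambda/(1+d(\lambda))\le1$ for $\lambda\ge0$, and
\[
\PP(w,w'\text{ have the same nucleus})=\EE\frac{\Lambda}{1+d(\Lambda)}\ge\EE\Lambda-\frac12\EE|\Lambda-\Lambda'| .
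\]
\end{lemma}

\subsection{From perimeter to noise sensitivity}

The next lemma is the exponential clock bound used in \cite{NS}. We include its short proof.

\begin{lemma}\label{lem:clocks}
If $k\ge q$, every partition $c\colon\RR^k\to[q]$ satisfies $\sum_i\Per(A_i)\ge\sqrt2\,\Psi(\mu(c))$. For $c_q$ the left side equals $\sqrt2\,g(q)$.
\end{lemma}

Denote by $\sm_L(c)=\sum_i\mu_i(c)\ind\{\mu_i(c)\le1/L\}$ the total mass of the small cells.

\begin{proposition}\label{prop:noise}
For all $L\ge1$ and $\beta>0$ there is $\theta_0\in(0,\pi/2]$ such that, for all $0<\theta\le\theta_0$ and every partition $c$ of a Euclidean space of any dimension,
\[
N_\theta(c)\ge\frac{\theta}{\sqrt\pi}\big(g(L)\sm_L(c)-\beta\big).
\]
\end{proposition}

\subsection{Lemmas on the torus}

In the next two lemmas, $\eta$ and $D$ belong to an arbitrary deterministic strategy, as in Section \ref{sec:torus}. Combining the triangle inequality with Fourier analysis in this problem goes back to \cite{FKO}.

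\begin{lemma}\label{lem:steps}
For all $s\ge0$ we have $\EE D(s\eps)\le2\eta(ms+1)$.
\end{lemma}

For $\rho\in(0,1)$ let $S\subset[n]$ contain each index independently with probability $\rho$. Let $W$ be the \emph{sparse Gaussian vector} with coordinates $W_i=\rho^{-1/2}\ind\{i\in S\}Z_i$, where $Z$ is independent of $S$. It has the same covariance as $\eps$. When $\rho$ is small, it can replace $\eps$ at almost no cost.

\begin{lemma}\label{lem:sparse}
For all $s\ge0$ we have $\EE D(sW)\le2\eta\big((1+84\sqrt\rho)\,ms+169\big)$.
\end{lemma}

The last lemma says that, seen through a Gaussian window, most of the torus is covered by cells of small mass.

\begin{lemma}\label{lem:small}
Let $\delta\in(0,1)$, $a\ge2$ and $L=\exp((1-\delta)^2a^2/2)$. There is $k_0=k_0(\delta,a)$ such that the following holds for $k\ge k_0$ and $4\pi^2kt\ge(1+\delta)^5a^2$. If $A\subset\TT^k$ is a Borel set whose translates by $\{0,1\}^k$ are pairwise disjoint, and $u(y)=\PP(y+\sqrt t\,Z\in A)$, then
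\[
\int_{\TT^k}u\,\ind\{u>1/L\}\dd y\le\frac{2|A|}{\delta^3a^2}.
\]
\end{lemma}

\section{Proof of Theorem \ref{thm:main} and Theorem \ref{thm:window}}\label{sec:game}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to consider sequences with $n\to\infty$ and $m/\sqrt n\to\infty$.

\medskip
\textbf{Construction of the strategy:} Put $\alpha=\pi/(2m)$ and $V=\ZZ_{2m}^n$. For $w\in\ZZ_{2m}^n$ let
\[
p_w(v)=m^{-n}\prod_{i=1}^n\sin^2\big(\alpha(w_i-v_i)\big).
\]
This is a probability density because $\sum_{j=0}^{2m-1}\sin^2(\alpha j)=m$. Weights of this form appear in \cite{AK,KORW}, where they are combined with a different sampling rule.

The players share the Poisson process of Section \ref{sec:laguerre} and a fixed lift $\hat v\in\ZZ_{4m}^n$ of each $v\in V$. If $(v,h)$ is the nucleus of $w$, then $p_w(v)>0$. So $w-v$ has a unique representative $j\in\{1,\dots,2m-1\}^n$, and we set $\ell(w)=\hat v+j$. If $X$ and $X+\eps$ have the same nucleus, their representatives are $j$ and $j+\eps$, and \eqref{eq:win} holds. Hence the value is at least the probability of sharing a nucleus.

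\medskip
\textbf{Estimate for this strategy:} Apply Lemma \ref{lem:agree} with $w=X$ and $w'=X+\eps$. By the addition formula for the sine,
\begin{equation}\label{eq:R}
\Lambda=R^2,\qquad R=\prod_{i=1}^n(\cos\alpha+U_i\sin\alpha),
\end{equation}
where the $U_i$ are independent and equal $\cot(\alpha j)$ with probability $m^{-1}\sin^2(\alpha j)$, $1\le j\le2m-1$. This law is symmetric, so it does not depend on $X$ or $\eps$. Moreover,
\begin{equation}\label{eq:U}
\EE U_i=0,\qquad\EE U_i^2=1-\frac1m,\qquad\EE|U_i|^{5/2}\le\frac1m\sum_{j=1}^{2m-1}\sin^{-1/2}(\alpha j)\le C
\end{equation}
with an absolute constant $C$. It follows that $1-n\alpha^2\le\EE R^2\le1$ and $\EE(R-1)^2\le2-2\cos^n\alpha\le n\alpha^2$.

Expanding the product gives $R=\cos^n\alpha+\cos^{n-1}\alpha\,\sin\alpha\sum_iU_i+R_2$, where $R_2$ collects the terms of degree at least two. By orthogonality, $\EE R_2^2$ is at most the probability that a binomial variable with parameters $n$ and $\sin^2\alpha$ is at least $2$. So $\EE R_2^2\le n^2\alpha^4/2$. Let primes denote independent copies. Since $R^2=1+2(R-1)+(R-1)^2$,
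\[
\frac12\EE|R^2-R'^2|\le\EE|R-R'|+\EE(R-1)^2\le\alpha\,\EE\Big|\sum_i(U_i-U_i')\Big|+2n\alpha^2 .
\]
By \eqref{eq:U} and Lyapunov's theorem, $n^{-1/2}\sum_i(U_i-U_i')$ converges in law to a centred Gaussian variable of variance $2$. Its second moments are bounded, so its absolute mean tends to $2/\sqrt\pi$. Lemma \ref{lem:agree} now gives
\[
1-\val(\cG_m^n)\le(1+o(1))\frac{2\alpha\sqrt n}{\sqrt\pi}+3n\alpha^2=(1+o(1))\frac{\sqrt{\pi n}}m .
\]

\medskip
\textbf{Choosing the parameters for the lower bound:} Fix $\delta\in(0,1/2)$ and put $\rho=\delta^2$. Choose $a\ge2$ so large that, with $L=\exp((1-\delta)^2a^2/2)$,
\begin{equation}\label{eq:a}
\frac{2}{\delta^3a^2}\le\delta,\qquad(1-\delta)g(L)-1\ge(1-\delta)^3a .
\end{equation}
This is possible since $g(L)\sim(1-\delta)a$ as $a\to\infty$. Let $\theta$ be the number $\theta_0$ of Proposition \ref{prop:noise} for this $L$ and $\beta=1$, and let $k_0$ be as in Lemma \ref{lem:small}. These numbers depend only on $\delta$. Put
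\[
t=\frac{(1+\delta)^5a^2}{4\pi^2(1-\delta)\rho n},\qquad s=2\sin(\theta/2)\sqrt{\rho t}.
\]
Then $s\sqrt n$ depends only on $\delta$, and
\begin{equation}\label{eq:s}
s\le\frac{(1+\delta)^{5/2}}{(1-\delta)^{1/2}}\cdot\frac{\theta a}{2\pi\sqrt n}.
\end{equation}
Far enough along the sequence we have $ms\ge1/\delta$ and $(1-\delta)\rho n\ge k_0$, and the random set $S$ has at least $(1-\delta)\rho n$ elements with probability at least $1-\delta$.

\medskip
\textbf{Estimate for an arbitrary strategy:} Take any deterministic strategy, with $\eta$, $c$ and $D$ as in Section \ref{sec:torus}. Fix a set $S$ with $k\ge(1-\delta)\rho n$ elements, and regard $\RR^S$ as a coordinate subspace of $\RR^n$. For $y\in\TT^n$ define a partition of $\RR^S$ by
\[
c_y(x)=c(y+\sqrt t\,x).
\]
Let $A_\tau$ be the cells of $c$, and let $u_\tau(y)=\mu_\tau(c_y)$. We apply Lemma \ref{lem:small} to the intersection of $A_\tau$ with each coset of $\TT^S$ and integrate over the cosets. For uniform $y$, this and \eqref{eq:a} give
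\[
1-\EE\sm_L(c_y)=2^{-n}\sum_\tau\int_{\TT^n}u_\tau\ind\{u_\tau>1/L\}\dd y\le2^{-n}\sum_\tau\delta|A_\tau|=\delta .
\]
Proposition \ref{prop:noise} and \eqref{eq:a} then yield
\begin{equation}\label{eq:low}
\EE N_\theta(c_y)\ge(1-\delta)^3\,\frac{\theta a}{\sqrt\pi}.
\end{equation}

Let $Z,Z'$ be standard Gaussian in $\RR^S$. The point $y+\sqrt t\,Z$ is uniform on $\TT^n$ and independent of $(Z,Z')$, and $Z_\theta-Z$ has the law of $2\sin(\theta/2)Z$. So the left side of \eqref{eq:low} equals $\EE[D(sW)\mid S]$. We average over $S$ and apply Lemma \ref{lem:sparse}, using $\sqrt\rho=\delta$ and $169\le169\,\delta ms$. This gives
\[
(1-\delta)^4\,\frac{\theta a}{\sqrt\pi}\le\EE D(sW)\le2\eta\,ms\,(1+253\delta).
\]
Inserting \eqref{eq:s}, we obtain
\[
\eta\ge\frac{(1-\delta)^{9/2}}{(1+\delta)^{5/2}(1+253\delta)}\cdot\frac{\sqrt{\pi n}}m .
\]
The strategy was arbitrary, and $\delta$ may be taken as small as we like. This proves the lower bound.
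\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:window}]
We use the strategy constructed above, now with $2\alpha\sqrt n\to\sigma$. By \eqref{eq:U}, the sum $n^{-1/2}\sum_iU_i$ is asymptotically standard Gaussian and $n^{-1}\sum_iU_i^2\to1$ in probability. Also $\alpha\max_i|U_i|\to0$ in probability, because $n\alpha^{5/2}\to0$. Taking logarithms in \eqref{eq:R} gives
\[
\log\Lambda=-n\alpha^2+2\alpha\sum_iU_i-\alpha^2\sum_iU_i^2+o_\PP(1).
\]
Hence $\Lambda$ converges in law to $\exp(\sigma Z-\sigma^2/2)$ with $Z$ one-dimensional. This is the likelihood ratio for the locations $0$ and $\sigma$ in the Gaussian-Voronoi tessellation.

The functions $d$ of Lemma \ref{lem:agree} then converge pointwise. They are $1$-Lipschitz, so they converge locally uniformly. Since the integrand $\lambda/(1+d(\lambda))$ is bounded by one, the probability of sharing a nucleus converges to the corresponding probability in the Gaussian-Voronoi tessellation. By \eqref{eq:K} below, the latter is $\int\dd v/K(v)$, where
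\[
K(v)=\int_\RR\max\Big\{\frac{\varphi(v')}{\varphi(v)},\frac{\varphi(v'-\sigma)}{\varphi(v-\sigma)}\Big\}\dd v' .
\]
The first entry of the maximum is the larger one exactly when $v'<v$. Therefore $K(v)=\Phi(v)/\varphi(v)+\Phi(\sigma-v)/\varphi(\sigma-v)$.
\end{proof}

\section{Proof of Theorem \ref{thm:simplex}}\label{sec:simplex}

Ledoux's inequality \cite{Led} states that $\PP(Z\in A,\,Z_\theta\notin A)\le\theta\Per(A)/\sqrt{2\pi}$ for $0\le\theta\le\pi/2$ and sets $A$ with piecewise smooth boundary. Summing over the cells of $c_q$ and using Lemma \ref{lem:clocks} gives $N_\theta(c_q)\le\theta g(q)/\sqrt\pi$. It remains to prove the first inequality of the theorem.

Put $r=\beta/4$. Choose $z\ge1/r$ so large that $L=\exp((1-2r)z^2/2)$ satisfies $g(L)\ge(1-2r)z$, and that $e^{-r^2z^2/2}\le r$. For each of the finitely many $q\le e^{z^2/2}$ we apply Proposition \ref{prop:noise} with $q$ in place of $L$ and error $\beta g(q)$. Since $\sm_q(c)=1$, this gives the claim for those $q$.

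Now let $q>e^{z^2/2}$ and $t=z^2/(2\log q)<1$. Define $\vartheta\in(0,\pi)$ by $\sqrt t\sin(\vartheta/2)=\sin(\theta/2)$. If $a_0$ is small, then $\vartheta$ exists and does not exceed the number $\theta_0$ of Proposition \ref{prop:noise} for $L$ and error $1$. Concavity of the sine gives $\vartheta\ge\theta/\sqrt t$.

For a standard Gaussian vector $Y$ put $c_Y(x)=c(\sqrt{1-t}\,Y+\sqrt t\,x)$. Since $1-t+t\cos\vartheta=\cos\theta$, we have $N_\theta(c)=\EE N_\vartheta(c_Y)$. The mass $u_i(Y)=\mu_i(c_Y)$ is the image of $\ind_{A_i}$ under the Ornstein-Uhlenbeck operator with correlation $\sqrt{1-t}$. Gaussian hypercontractivity \cite[Chapter 11]{OD} gives $\|u_i\|_{1+r}\le\|\ind_{A_i}\|_{1+r(1-t)}$. Therefore
\[
1-\EE\sm_L(c_Y)\le L^r\sum_i\EE u_i^{1+r}\le L^r\sum_i\mu_i(c)^{\frac{1+r}{1+r(1-t)}}\le L^rq^{-\frac{rt}{1+r}}\le e^{-r^2z^2/2}\le r .
\]
By Proposition \ref{prop:noise},
\[
N_\theta(c)\ge\frac{\theta}{\sqrt{\pi t}}\big((1-r)(1-2r)z-1\big)\ge(1-4r)\frac{\theta\sqrt{2\log q}}{\sqrt\pi}\ge(1-\beta)\frac{\theta g(q)}{\sqrt\pi}.
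\]
This completes the proof.\qed

\section{Proofs of technical lemmas}\label{sec:proofs}

\paragraph{Proof of Lemma \ref{lem:agree}:}
Write $p=p_w$ and $p'=p_{w'}$. A point $(v,h)$ with $p(v)p'(v)>0$ is the nucleus of both locations if and only if no other nucleus has smaller power at either of them. The region that must be empty has intensity measure $e^hK(v)$, where
\[
K(v)=\int_V\max\Big\{\frac{p(v')}{p(v)},\frac{p'(v')}{p'(v)}\Big\}\dd v' .
\]
By the Mecke formula, the probability of a common nucleus is
\begin{equation}\label{eq:K}
\int_{\{pp'>0\}}\int_\RR e^h\exp\big(-e^hK(v)\big)\dd h\dd v=\int_{\{pp'>0\}}\frac{\dd v}{K(v)} .
\end{equation}
With $\lambda=p'(v)/p(v)$ we have $p'(v)K(v)=\int\big(p'+(\lambda p-p')_+\big)=1+d(\lambda)$. This proves the identity.

Since $\EE\Lambda\le1$, we have $d(\lambda)\ge\lambda-1$. This gives both $\lambda/(1+d(\lambda))\le1$ and $\lambda/(1+d(\lambda))\ge\lambda-d(\lambda)$. Finally, $\EE d(\Lambda)=\frac12\EE|\Lambda-\Lambda'|$.\qed

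\paragraph{Proof of Lemma \ref{lem:clocks}:}
After discarding null cells we may assume that all $\mu_i>0$ and that $q\ge2$. By Theorem \ref{thm:MN} it suffices to treat the Voronoi cells of $q$ equidistant points. Since $k\ge q$, after an orthogonal map these cells are
\[
A_i=\{x\colon x_i+b_i>x_j+b_j\text{ for all }j\in[q]\setminus\{i\}\}
\]
for some real numbers $b_i$. The inner unit normals of $A_i$ are $(e_i-e_j)/\sqrt2$. Gaussian integration by parts therefore gives $\int_{A_i}x_i\dd\gamma=\Per(A_i)/\sqrt2$. If $I$ is the index of the cell containing $Z$, it follows that $\sum_i\Per(A_i)=\sqrt2\,\EE Z_I$. For $c_q$ this is $\sqrt2\,g(q)$.

The variables $E_i=-\log\Phi(Z_i)$ are independent and standard exponential. Let $J$ be the index minimizing $E_i/\mu_i$. Then $J$ has law $\mu$, and $E_J/\mu_J$ is standard exponential and independent of $J$. So, given $J=i$, the variable $Z_J$ has distribution function $\Phi^{1/\mu_i}$, and $\EE Z_J=\Psi(\mu)$. We always have $Z_I+b_I\ge Z_J+b_J$, and $I$ and $J$ have the same law. Hence $\EE Z_I\ge\Psi(\mu)$.\qed

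\paragraph{Proof of Proposition \ref{prop:noise}:}
The first step follows the compactness scheme of \cite{EO}. The second uses the random projection of \cite{GKR}.

\medskip
\textbf{Fixed dimension:} Fix $k\ge q$. We claim that for $\theta_j\downarrow0$ and any partitions $c^j\colon\RR^k\to[q]$,
\begin{equation}\label{eq:fixed}
\liminf_{j\to\infty}\Big(\frac{\sqrt\pi\,N_{\theta_j}(c^j)}{\theta_j}-\Psi(\mu(c^j))\Big)\ge0 .
\end{equation}
Since $\Psi$ is bounded, we may pass to a subsequence that realizes the lower limit and assume $N_{\theta_j}(c^j)/\theta_j\to\kappa<\infty$. By \eqref{eq:subadd}, $\limsup_jN_\vartheta(c^j)\le\kappa\vartheta$ for every $\vartheta>0$. Taking $\vartheta=l_0^{-1/2}$ in \eqref{eq:hermite} gives
\[
\limsup_{j\to\infty}\sum_{l>l_0}\|\Pi_l\mathbf c^j\|^2\le\frac{\kappa\,l_0^{-1/2}}{1-e^{-1/2}}\qquad\text{for every }l_0\ge1 .
\]
The polynomials of degree at most $l_0$ on $\RR^k$ form a finite-dimensional space. Hence a subsequence of $(\mathbf c^j)$ converges in $L^2(\gamma)$. The limit is the indicator vector of a partition $c$ with cells $A_i$. It satisfies $\mu(c)=\lim\mu(c^j)$ and $N_\vartheta(c)\le\kappa\vartheta$ for all $\vartheta>0$.

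For $0<r<1$ let $f_i(x)=\PP(rx+\sqrt{1-r^2}\,Z\in A_i)$, which is a smooth function. If $(\tilde Z,\tilde Z_\vartheta)$ is an independent copy of $(Z,Z_\vartheta)$, then $r(Z,Z_\vartheta)+\sqrt{1-r^2}\,(\tilde Z,\tilde Z_\vartheta)$ has the law of $(Z,Z_\vartheta)$. By Jensen's inequality,
\[
\sum_i\EE|f_i(Z_\vartheta)-f_i(Z)|\le\sum_i\EE|\ind_{A_i}(Z_\vartheta)-\ind_{A_i}(Z)|=2N_\vartheta(c)\le2\kappa\vartheta .
\]
Divide by $\vartheta$ and let $\vartheta\to0$. Fatou's lemma gives
\[
\sqrt{2/\pi}\,\sum_i\EE|\nabla f_i(Z)|=\sum_i\EE|\langle\nabla f_i(Z),Z'\rangle|\le2\kappa .
\]
As $r\to1$ we have $f_i\to\ind_{A_i}$ in $L^1(\gamma)$. Integrating by parts in the definition of perimeter shows that $\Per(A_i)\le\liminf_{r\to1}\EE|\nabla f_i(Z)|$. Thus $\sum_i\Per(A_i)\le\sqrt{2\pi}\,\kappa$, and Lemma \ref{lem:clocks} gives $\sqrt\pi\,\kappa\ge\Psi(\mu(c))$. This proves \eqref{eq:fixed}.

\medskip
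\textbf{Arbitrary dimension:} Fix $q$. By uniform continuity of $\Psi$ we can choose $k\ge q$ with the following property. Whenever $\mu$ is a probability vector on $[q]$ and $\tilde\mu$ is a random one with $\EE|\tilde\mu-\mu|^2\le k^{-1/2}$, we have $\EE\Psi(\tilde\mu)\ge\Psi(\mu)-\beta/3$. By \eqref{eq:fixed} there is $\vartheta\in(0,\pi/2]$ such that
\begin{equation}\label{eq:onek}
\sqrt\pi\,N_\vartheta(\tilde c)/\vartheta\ge\Psi(\mu(\tilde c))-\beta/3\qquad\text{for all }\tilde c\colon\RR^k\to[q].
\end{equation}

Let $c\colon\RR^d\to[q]$ be a partition, with $d$ arbitrary. Let $G$ be a $d\times k$ matrix with independent standard Gaussian entries, and set $\tilde c(x)=c(Gx/|x|)$ for $x\in\RR^k\setminus\{0\}$. If $x$ and $x'$ enclose the angle $\psi$, then $(Gx/|x|,Gx'/|x'|)$ has the law of $(Z,Z_\psi)$ in $\RR^d$.

First take $x,x'$ to be independent standard Gaussian vectors. Since $\EE\mu(\tilde c)=\mu(c)$, formula \eqref{eq:hermite} gives
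\[
\EE|\mu(\tilde c)-\mu(c)|^2=\EE\sum_{l\ge1}\cos^l\psi\,\|\Pi_l\mathbf c\|^2\le\EE|\cos\psi|\le k^{-1/2}.
\]
Next take $(x,x')$ with the law of $(Z,Z_\vartheta)$ in $\RR^k$. Then $\EE\psi=\vartheta$. Indeed, an independent uniform hyperplane through the origin separates $x$ from $x'$ with probability $\psi/\pi$ given the two points, and with probability $\vartheta/\pi$ given the hyperplane. By \eqref{eq:subadd}, for $0<\theta\le\pi/2$,
\[
\EE N_\vartheta(\tilde c)=\EE N_\psi(c)\le(\vartheta/\theta+1)N_\theta(c).
\]
Taking expectations in \eqref{eq:onek} now gives
\[
(1+\theta/\vartheta)\sqrt\pi\,N_\theta(c)/\theta\ge\Psi(\mu(c))-2\beta/3 .
\]
Since $\Psi$ is bounded, there is $\theta_0=\theta_0(q,\beta)$ such that, in every dimension,
\begin{equation}\label{eq:allk}
\sqrt\pi\,N_\theta(c)/\theta\ge\Psi(\mu(c))-\beta\qquad\text{for }0<\theta\le\theta_0 .
\end{equation}

\medskip
\textbf{Arbitrarily many cells:} Given a partition $c$, merge two cells of mass at most $1/(2L)$, and repeat as long as this is possible. The resulting partition $c'$ has at most $q=\lceil2L\rceil+1$ cells, and $N_\theta(c')\le N_\theta(c)$. Every cell of $c$ with mass at most $1/L$ lies in a cell of $c'$ with mass at most $1/L$. Since $g$ is non-negative and increasing, $\Psi(\mu(c'))\ge g(L)\sm_L(c)$. Applying \eqref{eq:allk} to $c'$ completes the proof.\qed

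\paragraph{Proof of Lemma \ref{lem:steps}:}
Let $y$ be uniform on $\TT^n$. The point $z=2\lfloor my\rfloor$ is a uniform even point of $\ZZ_{4m}^n$, and it is independent of the fractional part $\{my\}$. We have $c(y)=c_0(z)$ and $c(y+s\eps)=c_0(z+2\Delta)$, where $\Delta=\lfloor\{my\}+ms\eps\rfloor$ is independent of $z$.

The coordinates of $\Delta$ are independent and symmetric, and they are bounded in absolute value by $J=\lceil ms\rceil$. We may thus write $\Delta_i=\eps_i'|\Delta_i|$, where the $\eps_i'$ are uniform signs, independent of each other, of $z$ and of the absolute values. For $1\le l\le2J$ put
\[
\eps^{(l)}_i=\begin{cases}\eps_i',&l\le J+|\Delta_i|,\\-\eps_i',&l>J+|\Delta_i|.\end{cases}
\]
Then $\sum_l\eps^{(l)}=2\Delta$, and each $\eps^{(l)}$ is uniform on $\{-1,1\}^n$. Given all these steps, the point $z+\sum_{l'<l}\eps^{(l')}$ is a uniform even point or a uniform odd point, according to the parity of $l$. By \eqref{eq:eta}, each step changes the colour with probability $\eta$. Hence $\EE D(s\eps)\le2J\eta\le2\eta(ms+1)$.\qed

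\paragraph{Proof of Lemma \ref{lem:sparse}:}
Parseval's identity, applied to the indicators of the cells of $c$, gives
\begin{equation}\label{eq:parseval}
D(w)=\sum_{\xi\in\pi\ZZ^n}\omega(\xi)\big(1-\cos\langle\xi,w\rangle\big)
\end{equation}
with weights $\omega(\xi)\ge0$ of total sum one. It therefore suffices to compare characteristic functions. That of $W_i$ is $\chi(x)=1-\rho+\rho\,e^{-x^2/(2\rho)}$. We have $\chi\ge1-\rho$, and convexity gives $\chi(x)\ge e^{-x^2/2}$. In particular $\chi(x)\ge\cos x\ge0$ for $|x|\le\pi/2$.

Let $x\in\RR^n$ and $I=\{i\colon|x_i|>\pi/2\}$, so that $\#I\le|x|^2$. Then
\begin{equation}\label{eq:char}
\prod_i\chi(x_i)\ge(1-\rho)^{\#I}\prod_{i\notin I}\cos x_i\ge\prod_i\cos x_i-\min\{1,\rho|x|^2\}.
\end{equation}
To bound the last term, put $T=\sqrt\rho\,\langle\eps,x\rangle$. Since $\EE T^4\le3(\EE T^2)^2$, the Paley-Zygmund inequality gives $\PP(T^2\ge\rho|x|^2/2)\ge1/12$. Also $1-(\sin T)/T\ge\min\{1,T^2\}/7$. Hence
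\[
\int_0^1\Big(1-\prod_i\cos(\lambda\sqrt\rho\,x_i)\Big)\dd\lambda=\EE\Big(1-\frac{\sin T}T\Big)\ge\frac{\min\{1,\rho|x|^2\}}{168}.
\]
We use this bound and \eqref{eq:char} at $x=s\xi$, and sum against $\omega(\xi)$. By \eqref{eq:parseval},
\[
\EE D(sW)\le\EE D(s\eps)+168\int_0^1\EE D(\lambda\sqrt\rho\,s\eps)\dd\lambda .
\]
The claim now follows from Lemma \ref{lem:steps}.\qed

\paragraph{Proof of Lemma \ref{lem:small}:}
We may assume $|A|>0$. Then $u$ is smooth, $0<u<1$ and $\int u=|A|$. Disjointness of the translates gives
\begin{equation}\label{eq:disjoint}
\sum_{i=1}^ku(y+e_i)\le1 .
\end{equation}
We test a Poincar\'e inequality with a function of $u$, in the manner of \cite{Brooks}.

\medskip
\textbf{An inequality on the circle:} Let $f\ge0$ be Lipschitz on $\TT$, and put
\[
Q=\int_\TT f(x)^2\,\ind\{f(x+1)>0\}\dd x .
\]
The set $B=\{x\colon f(x)>0,\ f(x+1)=0\}$ is disjoint from $B+1$, so $|B|\le1$. Moreover $\int_{\TT\setminus B}f^2=Q$. By Chebyshev's inequality, the open set where $f>b:=\sqrt{Q/\delta}$ has measure at most $1+\delta<2$. Wirtinger's inequality on each of its arcs gives $\|(f-b)_+\|_2\le(1+\delta)\pi^{-1}\|f'\|_2$. Therefore $\|f\|_2\le(1+\delta)\pi^{-1}\|f'\|_2+\sqrt{2Q/\delta}$. Squaring, with $(x+y)^2\le(1+\delta)x^2+2y^2/\delta$, we get
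\begin{equation}\label{eq:circle}
\int_\TT f^2\le\frac{(1+\delta)^3}{\pi^2}\int_\TT f'^2+\frac{4Q}{\delta^2}.
\end{equation}

\medskip
\textbf{The test function:} Put $\zeta=\sqrt{2\log(1/u)}$, $H=(1-\zeta/a)_+$ and $f=\sqrt u\,H$. The function $f$ is Lipschitz on $\TT^k$, and it is positive exactly where $u>e^{-a^2/2}$. By \eqref{eq:disjoint}, for every $y$ at most $e^{a^2/2}$ indices $i$ satisfy $f(y+e_i)>0$. We apply \eqref{eq:circle} on all coordinate circles, integrate, and sum over the $k$ directions. This gives
\[
k\int f^2\le\frac{(1+\delta)^3}{\pi^2}\int|\nabla f|^2+\frac{4e^{a^2/2}}{\delta^2}\int f^2 .
\]
Choose $k_0$ so that $4e^{a^2/2}/\delta^2\le k_0\delta/(1+\delta)$. The assumption on $t$ then implies
\begin{equation}\label{eq:dirichlet}
4t\int|\nabla f|^2\ge\frac{4\pi^2kt}{(1+\delta)^4}\int f^2\ge(1+\delta)a^2\int uH^2 .
\end{equation}

\medskip
\textbf{The gradient bound:} For a unit vector $\nu$, the quantity $\sqrt t\,\partial_\nu u(y)/u(y)$ is the conditional mean of $\langle\nu,Z\rangle$ given $y+\sqrt t\,Z\in A$. Jensen's inequality yields $\exp(r\sqrt t\,\partial_\nu u/u)\le e^{r^2/2}/u$ for $r>0$. Taking $r=\zeta$ gives $\sqrt t\,|\nabla u|/u\le\zeta$, that is, $|\nabla\zeta|\le t^{-1/2}$.

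Now $f=e^{-\zeta^2/4}(1-\zeta/a)_+$. Using $\zeta H\le aH$, $\zeta H\le a/4$ and $a\ge2$, we obtain almost everywhere
\[
4t|\nabla f|^2\le u\,(\zeta H+2/a)^2\le u\,(a^2H^2+2).
\]
Together with \eqref{eq:dirichlet} this gives $\delta a^2\int uH^2\le2|A|$. On the set $\{u>1/L\}$ we have $\zeta<(1-\delta)a$, and hence $H>\delta$. The lemma follows.\qed

\end{document}
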